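\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Met}{\mathcal M}
\newcommand{\e}{\mathbf e}
\newcommand{\Bl}{B_{\mathrm l}}
\newcommand{\Br}{B_{\mathrm r}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\gp}[1]{\langle #1\rangle}
\allowdisplaybreaks[1]
\title{\bfseries Finite presentations of solvable groups:\\
arithmetical completeness via Frobenius bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}
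\begin{document}
\maketitle

\begin{abstract}
Jayadevan proved that the finite presentations of metabelian groups can
be recursively enumerated. We settle the enumeration problem for every
derived length:
\[
 \{P:G(P)^{(d)}=1\}\text{ is recursively enumerable}
 \quad\Longleftrightarrow\quad d\le2 .
\]
For $d\ge3$ this set is $\Pi^0_2$-complete, and solvability with no bound
on the length is $\Sigma^0_3$-complete. Amenability and residual
finiteness of finitely presented groups are $\Pi^0_2$-complete. The
results on solvability and residual finiteness answer two parts of a
problem of Chiodo. All the lower bounds come from one construction,
which turns a co-enumerable directed graph into a finitely presented
group of affine Steinberg type. We also extend Jayadevan's enumeration
to the varieties defined by $[\gamma_aG,G']\le Z_n(G)$.
\end{abstract}

\section{The completeness theorem}
\label{sec:introduction}

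Let $P$ range over finite presentations in the variety of all groups, and
let $G(P)$ be the group presented. Write $G^{(d)}$, $\gamma_aG$ and
$Z_n(G)$ for the terms of the derived, lower central and upper central
series. Put
\begin{gather*}
 \Sol_d=\{P:G(P)^{(d)}=1\},\qquad \Sol=\bigcup_d\Sol_d,\\
 \Met_{a,n}=\{P:[\gamma_aG(P),G(P)']\le Z_n(G(P))\}.
\end{gather*}
Thus $\Sol_2=\Met_{2,0}$ consists of the presentations of metabelian
groups. Completeness and hardness refer to many-one reductions.

\begin{theorem}
\label{thm:main}
\leavevmode
\begin{enumerate}
\item[\rm(i)] $\Met_{a,n}$ is recursively enumerable for all $a\ge2$ and
$n\ge0$.
\item[\rm(ii)] $\Sol_d$ is $\Pi^0_2$-complete for every $d\ge3$, and so is
$\{P:\gamma_3(G(P)')=1\}$.
\item[\rm(iii)] $\Sol$ is $\Sigma^0_3$-complete.
\end{enumerate}
In particular, $\Sol_d$ is recursively enumerable if and only if $d\le2$.
\end{theorem}

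The enumerability of $\Sol_2$, which was Kourovka Problem~17.124, is due
to Jayadevan \cite[Theorem~1.1]{Jay}. Part~(i) extends that theorem and
uses it. Parts~(ii) and~(iii) are independent of it. They show that for
$d\ge3$ no system of finite witnesses exists, even if witnesses may be
checked with an oracle for the halting problem. The change is already
visible between the laws $[G'',G]=1$ and $[G'',G']=1$.

The lower bounds follow from a stronger statement. Let $(W_e)_{e\in\N}$
be the standard list of recursively enumerable subsets of $\N$.

\begin{theorem}
\label{thm:separation}
From $e\in\N$ one can compute finite presentations of groups $G_e$ and
$H_e$ such that
\begin{align*}
 W_e=\N&\ \Longrightarrow\
   \gamma_3(G_e')=1\text{ and $G_e$ is residually finite},\\
 W_e\ne\N&\ \Longrightarrow\
   F_2\le G_e\text{ and $G_e$ has unsolvable word problem},\\
 W_e\text{ cofinite}&\ \Longrightarrow\ H_e'\text{ is nilpotent},\\
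 W_e\text{ not cofinite}&\ \Longrightarrow\
   H_e\text{ satisfies no nontrivial law}.
\end{align*}
\end{theorem}

\begin{corollary}
\label{cor:properties}
For finite presentations, each of the following properties is
$\Pi^0_2$-complete: amenability, residual finiteness, having no subgroup
$F_2$, and satisfying a fixed law $w$ with $1\ne w\in\gamma_3(F_n')$.
Each of the following is $\Sigma^0_3$-complete: being
nilpotent-by-abelian, being virtually solvable, and satisfying some
nontrivial law.
\end{corollary}

Chiodo \cite[Problem~2]{Chiodo}, following Miller \cite{Miller}, asked for
the positions of four properties in the arithmetical hierarchy. The first
two are solvability and residual finiteness. Rauzy \cite{Rauzy} showed
that the finitely presented residually finite groups cannot be
enumerated. Earlier completeness results for finite presentations concern
solvability of the word problem \cite{BR} and torsion-freeness
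\cite{Lempp}. For effectively given countable groups, Bilanovic, Chubb
and Roven \cite{BCR} proved that solvability of recursive presentations
is $\Sigma^0_3$-complete, and Eagle, Goldbring, McNicholl and Miller
\cite[Theorem~6.5]{EGMM} proved that amenability is $\Pi^0_2$-complete.
Those two results do not pass through the Higman embedding, which
introduces free subgroups.

The simulation of counter machines in finitely presented solvable groups
is due to Kharlampovich \cite{Kh81}; see also \cite{KMS}. Her work on
the law $[\gamma_3(G'),G]=1$ \cite{Kh89} already locates unsolvability
of the word problem in $\gamma_3(G')$. Like her, we obtain finite
presentations by the device of Baumslag \cite{Baumslag} and Remeslennikov
\cite{Rem}. Her groups are solvable whatever the machine does. Here
solvability itself depends on the machine, through effective
constructions
\[
 \text{directed graph }\Gamma\ \longmapsto\
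 \text{quadratic algebra }\A\ \longmapsto\
 \text{finitely presented group }G_\Gamma .
\]
The algebra is nilpotent when the walks in $\Gamma$ have bounded length.
The group has five root subgroups arranged in a cycle, and a diagonal
subgroup that acts on them as in Abels's group \cite{Abels}. The
derivation of all Steinberg relations from the short ones follows the
method of Krsti\'c and McCool \cite{KM}.

One family of outer commutator laws remains undecided. Let $w$ be a
bracketing of distinct variables with $\nu$ innermost brackets. If
$\nu\le1$, then $w$ is a nilpotency law and can be checked on generators.
If $\nu\ge3$, then $w\in\gamma_3(F_n')$ and
Corollary~\ref{cor:properties} applies. If $\nu=2$, the law has the form
$[\gamma_aG,\gamma_bG]\le Z_n(G)$ with $a\ge b\ge2$.
Theorem~\ref{thm:main}(i) covers $b=2$; we do not settle $b\ge3$.

\section{Conventions and classical inputs}
\label{sec:classical}

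Our notation is $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$, so that
\[
 [ab,c]=[a,c]^b[b,c],\qquad [a,bc]=[a,c][a,b]^c .
\]
Vector spaces and tensor products are over $\F=\F_5$, and $E_{ij}$
denotes a matrix unit. Put
\[
 O=\F[\xi,\xi^{-1},(1+\xi)^{-1}],\qquad
 T=\gp{\xi,1+\xi}\le O^\times,\qquad \varphi(f)=f^5 .
\]
The group $T\cong\Z^2$ spans $O$, and
$O=\bigoplus_{i=0}^4\xi^i\varphi(O)$.

Besides Jayadevan's theorem we use the following results.
\begin{enumerate}
\item[(C1)] $\{e:W_e=\N\}$ is $\Pi^0_2$-complete and
$\{e:W_e\text{ is cofinite}\}$ is $\Sigma^0_3$-complete
\cite[Chapter~IV]{Soare}.
\item[(C2)] Every primitive-recursive function is computed by a loop
program, that is, a program built from clearing, copying and incrementing
registers by concatenation and bounded iteration \cite{MR}.
\item[(C3)] Finitely generated metabelian groups are residually finite
\cite{Hall}.
\item[(C4)] If $G$ is finitely presented and solvable, then $G/G''$ is
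finitely presented \cite{BS}.
\item[(C5)] Given a finite presentation of a nilpotent group and finitely
many words, one can compute a finite presentation, on those words, of the
subgroup they generate \cite{BCRS}.
\item[(C6)] A group on $n\ge1$ generators is amenable if and only if
$\sup_{m\ge1}c_m^{1/m}=2n$, where $c_m$ counts the words of length $m$,
reduced or not, that represent $1$ \cite{Kesten}.
\end{enumerate}
We also use the standard facts that free groups are residually finite
$5$-groups and that finitely presented residually finite groups have
solvable word problem. The next lemma goes back to \cite{Baumslag,Rem}.
We prove it in order to have explicit relators.

\begin{lemma}[Baumslag--Remeslennikov presentation]
\label{lem:baumslag}
The group $O^{\otimes r}\rtimes T^r$ is presented by a generator $a$,
commuting generators $\sigma_1,\tau_1,\ldots,\sigma_r,\tau_r$, and the
relations
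\[
 a^5=1,\qquad a^{\tau_j}=aa^{\sigma_j},\qquad [a^\mu,a^{\mu'}]=1,
\]
where $\mu,\mu'$ range over the squarefree monomials in
$\sigma_1,\ldots,\sigma_r$.
\end{lemma}

\begin{proof}
Let $b,c$ be conjugates of $a$ under $T^r$, and put
$\sigma=\sigma_j$, $\tau=\tau_j$. Suppose that $b,b^\sigma$ commute with
$c,c^\sigma$. Assume that $b^{\sigma^h}$ commutes with $c^{\sigma^i}$ for
$|h-i|\le m$, as is the case for $m=1$. Conjugating
$[b,c^{\sigma^m}]=1$ by $\tau$ gives
\[
 [bb^\sigma,\,c^{\sigma^m}c^{\sigma^{m+1}}]=1,
 \qquad\text{hence}\qquad [b,c^{\sigma^{m+1}}]=1 .
\]
By symmetry and induction, $\gp{b^{\sigma^i}:i\in\Z}$ commutes with
$\gp{c^{\sigma^i}:i\in\Z}$. Each of these groups is mapped into itself by
$\tau$. Conjugation by a large power of $\tau$ therefore gives
$[b^g,c^{g'}]=1$ for all $g,g'\in\gp{\sigma,\tau}$.

Apply this for $j=1,\ldots,r$ in turn. After step $j$ we have
$[a^{g\mu},a^{g'\mu'}]=1$ for
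$g,g'\in\gp{\sigma_1,\tau_1,\ldots,\sigma_j,\tau_j}$ and squarefree
$\mu,\mu'$ in $\sigma_{j+1},\ldots,\sigma_r$. So $\nc a$ is abelian. It
is a cyclic module over
$\F[T^r]/(\tau_j-1-\sigma_j:1\le j\le r)=O^{\otimes r}$, and the natural
epimorphism onto $O^{\otimes r}\rtimes T^r$ is injective.
\end{proof}

\section{Counter machines and Frobenius bimodules}
\label{sec:machines}

A \emph{machine} $M$ has $k$ counters with values in $\N$ and finitely
many states. Each state $q$ carries exactly one of these instructions:
\begin{itemize}
\item $\mathsf{inc}(j,q')$: increase counter $j$ and go to $q'$;
\item $\mathsf{dec}(j,q',q'')$: if counter $j$ is positive, decrease it
and go to $q'$; otherwise go to $q''$;
\item $\mathsf{stop}$.
\end{itemize}
Let $Z_M$ be the vector space generated by symbols $(q,c)$, $c\in\N^k$,
in which each configuration equals its successor and each stopping
configuration is $0$. Call two infinite runs equivalent if they meet. The
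equivalence classes form a basis of $Z_M$. Since all configurations
contribute, we need control of the runs from arbitrary starting points,
a requirement familiar from Davis \cite{Davis}.

\begin{lemma}[Prescribed runs]
\label{lem:machine}
Fix primitive-recursive functions
$f_1,\ldots,f_r:\N\to\N\cup\{\bot\}$, and let $f_0$ be the identity. From
$e$ one can compute a machine $M$ with states $q_0,\ldots,q_r$, among
others, such that $Z_M$ has a basis $(z_n)_{n\notin W_e}$ and
\[
 (q_h,c)=z_{f_h(c_1)}\qquad(0\le h\le r,\ c\in\N^k).
\]
Here $z_n=0$ for $n\in W_e\cup\{\bot\}$.
\end{lemma}

\begin{proof}
Call a program \emph{guarded} if it is built from increments and the
empty program by concatenation and by loops
\[
 \text{while $c_j>0$: decrease $c_j$, then run $\Pi$},
\]
where $\Pi$ is guarded and contains no increment of $c_j$. Such a program
is a block of $\mathsf{inc}$ and $\mathsf{dec}$ states. By induction on
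its structure, it reaches its exit from every one of its states and for
all counter values. Guarded programs can clear and copy counters. They
perform a bounded iteration by first copying the bound to a fresh
counter. By (C2) they compute all primitive-recursive functions.

Let $q_0$ begin a guarded program that first increases $c_2$ and clears
$c_3,\ldots,c_k$. It then sets $c_3=1$ if $c_1$ enters $W_e$ within $c_2$
steps, leaving all other counters as it found them. For $h\ge1$, let
$q_h$ begin a guarded program that clears $c_2,\ldots,c_k$ and then sets
$c_3=1$ if $f_h(c_1)=\bot$, and replaces $c_1$ by $f_h(c_1)$ otherwise.
All these programs exit to a test of $c_3$, which leads to
$\mathsf{stop}$ if $c_3>0$ and to $q_0$ if $c_3=0$.

Every run stops or reaches $q_0$. The run from $(q_0,c)$ stops if
$c_1\in W_e$. Otherwise it passes through $(q_0,(c_1,y,0,\ldots,0))$ for
every $y>c_2$, and its first counter has the same value at every visit to
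$q_0$. Thus two infinite runs from $q_0$ meet exactly when they start
with the same first counter. This gives the basis and the formula.
\end{proof}

We next find a counter inside the ring $O$. The operator $D$ below is a
sum of two Cartier operators.

\begin{lemma}[Frobenius counter]
\label{lem:counter}
Put $S(f)=\xi\varphi(f)$, $\Theta=\{1,\ \xi^2-\xi,\ \xi^3,\ \xi^4\}$ and
$C=\bigoplus_{w\in\Theta}w\varphi(O)$. Then $S$ is injective and
$O=\bigoplus_{n\ge0}S^nC$.
\end{lemma}

\begin{proof}
Define $D\bigl(\sum_{i=0}^4\xi^i\varphi(f_i)\bigr)=f_1+f_2$. Then
\[
 DS=1,\qquad \ker D=C,\qquad D(\varphi(g)f)=gD(f).
\]
So $O=C\oplus SO$, and the sum of the spaces $S^nC$ is direct.

The ring $O$ is spanned by the $\xi^m$ with $m\in\Z$ and the
$(1+\xi)^{-m}$ with $m\ge1$. We have
\[
 D(\xi^m)\in\F\,\xi^{\lfloor m/5\rfloor},\qquad
 D\bigl((1+\xi)^{-m}\bigr)\in\F\,(1+\xi)^{-\lceil m/5\rceil}.
\]
Iteration leads to multiples of $1$, $\xi^{-1}=\xi^4\varphi(\xi^{-1})$ and
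$(1+\xi)^{-1}=(1+\xi)^4\varphi((1+\xi)^{-1})$. These three elements are
killed by $D$, the last because $\binom41+\binom42=0$ in $\F$. Hence $D$
is locally nilpotent, and every $f$ is the finite sum
$\sum_nS^n(1-SD)D^nf$, where $(1-SD)O\subseteq C$.
\end{proof}

For a machine $M$ with $k$ counters put $R=O^{\otimes k}$ and
$C_k=C^{\otimes k}$. Let $\xi_j,\varphi_j,S_j$ be the copies of
$\xi,\varphi,S$ in the $j$th factor, and let $\varphi_0$ be the identity.
With $S^c=S_1^{c_1}\cdots S_k^{c_k}$, Lemma~\ref{lem:counter} gives
\begin{equation}
\label{eq:counters}
 R=\bigoplus_{c\in\N^k}S^cC_k,\qquad
 \sum_{w\in\Theta}w(\xi_j)\varphi_j(R)=\bigoplus_{c_j=0}S^cC_k .
\end{equation}
Define an $R$-bimodule, with $q$ ranging over the states, by
\begin{equation}
\label{eq:bimodule}
 B=\bigoplus_q\bigoplus_{j=0}^k\e_{q,j}R,\qquad
 f\cdot(\e_{q,j}g)\cdot f'=\e_{q,j}\,\varphi_j(f)gf' ,
\end{equation}
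and write $\e_q=\e_{q,0}$. On each side $B$ is free with an explicit
finite basis. Let $\Br$ be the right submodule generated by all
$\e_{q,j}-\e_q$. Let $\Bl$ be the left submodule generated by the
following elements, according to the instruction at $q$:
\[
\begin{array}{ll}
 \mathsf{inc}(j,q'):&\e_q-\e_{q',j}\xi_j,\\[3pt]
 \mathsf{dec}(j,q',q''):&\e_{q,j}\xi_j-\e_{q'},\qquad
      (\e_{q,j}-\e_{q'',j})w(\xi_j)\quad(w\in\Theta),\\[3pt]
 \mathsf{stop}:&\e_q .
\end{array}
\]

\begin{lemma}[Simulation]
\label{lem:simulation}
The map $\e_qS^c\eta\mapsto(q,c)\otimes\eta$, for $\eta\in C_k$, induces
an isomorphism of vector spaces $B/(\Bl+\Br)\cong Z_M\otimes C_k$.
\end{lemma}

\begin{proof}
We have $B/\Br=\bigoplus_q\e_qR$. The left multiples by $f\in R$ of the
four kinds of generator of $\Bl$ have images
\[
 \e_qf-\e_{q'}S_jf,\qquad \e_qS_jf-\e_{q'}f,\qquad
 (\e_q-\e_{q''})w(\xi_j)\varphi_j(f),\qquad \e_qf .
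\]
By \eqref{eq:counters}, these span the relations of $Z_M$ tensored with
$C_k$.
\end{proof}

\section{Quadratic algebras from directed graphs}
\label{sec:algebras}

A \emph{graph} $\Gamma$ is a set of ordered pairs of positive integers,
called edges, whose complement is recursively enumerable. It is given by
an index of that complement. Loops are allowed, and a walk may repeat
vertices and edges. Put
\[
 I=\{(l,a):l\ge1,\ a\in\Z/l\},\qquad
 \rho(l,a)=(l,a+1),\qquad |(l,a)|=l .
\]
Let $\chi(l,a)$ be $1$ if $a=0$ and $0$ otherwise. Identify $I\times I$
with $\N$ primitive recursively. Apply Lemma~\ref{lem:machine} to the set
$\{(\alpha,\beta):(|\alpha|,|\beta|)\notin\Gamma\}$ and to four functions.
The first two are
\[
 f_1(\alpha,\beta)=(\alpha,\rho\beta),\qquad
 f_2(\alpha,\beta)=(\rho\alpha,\beta).
\]
The function $f_3$ fixes $(\alpha,\beta)$ if $\chi(\beta)=1$, the function
$f_4$ fixes it if $\chi(\alpha)=1$, and their other values are $\bot$. We
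obtain a machine $M$ and elements $z_{\alpha\beta}\in Z_M$. Those with
$(|\alpha|,|\beta|)\in\Gamma$ form a basis, and the others vanish.

Let $B$ be the bimodule of $M$. Give $B^{\otimes m}$ the \emph{outer}
bimodule structure: $R$ acts on the left of the first factor and on the
right of the last. Put
\begin{gather*}
 \kappa_1=\e_{q_1}\otimes\e_{q_2}-\e_{q_0}\otimes\e_{q_0},\qquad
 \kappa_2=\e_{q_3}\otimes\e_{q_0}-\e_{q_0}\otimes\e_{q_4},\\[3pt]
 K=\Bl\otimes B+B\otimes\Br+R\kappa_1R+R\kappa_2R .
\end{gather*}
Then $K$ is a sub-bimodule of $B\otimes B$ with an explicit finite
generating set. Define a graded algebra without identity by
\[
 \A=\bigoplus_{m\ge1}\A_m,\qquad \A_m=B^{\otimes m}/J_m,\qquad
 J_m=\sum_{a+b=m-2}B^{\otimes a}\otimes K\otimes B^{\otimes b}.
\]
Each $\A_m$ inherits the outer bimodule structure.

\begin{proposition}[Walks and products]
\label{prop:algebra}
\leavevmode
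\begin{enumerate}
\item[\rm(a)] If $m\ge1$ and $\Gamma$ has no walk with $m$ edges, then
$\A_{m+2}=0$.
\item[\rm(b)] There are elements $b_{ll'}\in B$, computable from $l,l'$,
and a homomorphism $\theta$ from $\A$ to the algebra of finitely
supported $I\times I$ matrices over a polynomial ring $\F[\zeta]$, such
that
\[
 \theta(b_{ll'})=\zeta E_{(l,0),(l',0)}\quad\text{if }(l,l')\in\Gamma,
 \qquad b_{ll'}^3=0\quad\text{if }(l,l')\notin\Gamma .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\overline\A$ be the quotient of $\A$ by the ideal generated by
$\Bl+\Br$. Since $\Bl B=B\Br=0$ in $\A$, we have $B(\Bl+\Br)B=0$.
Therefore $\overline\A_m=0$ implies $\A_{m+2}=0$.

By Lemmas~\ref{lem:machine} and~\ref{lem:simulation}, $\overline\A$ is
generated by the space $Z_M\otimes C_k$ subject to the following
relations, where $z^\eta=z\otimes\eta$:
\begin{equation}
\label{eq:matching}
 z_{\alpha,\rho\beta}^{\eta}\,z_{\rho\alpha',\beta'}^{\eta'}
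   =z_{\alpha\beta}^{\eta}\,z_{\alpha'\beta'}^{\eta'},\qquad
 \bigl(\chi(\beta)-\chi(\alpha')\bigr)
   z_{\alpha\beta}^{\eta}\,z_{\alpha'\beta'}^{\eta'}=0 .
\end{equation}
The sequence $(\chi(\rho^n\beta))_{n\ge0}$ determines $\beta$. If
$\beta\ne\alpha'$, iteration of the first relation followed by the second
therefore gives $z_{\alpha\beta}^\eta z_{\alpha'\beta'}^{\eta'}=0$. So a
nonzero product of $m$ of these generators determines a walk with $m$
edges. This proves (a).

Choose $\eta_0=1\in C_k$ and a linear form $\lambda$ on $C_k$ with
$\lambda(\eta_0)=1$. For $(|\alpha|,|\beta|)\in\Gamma$ put
$\theta(z_{\alpha\beta}^\eta)=\lambda(\eta)\zeta E_{\alpha\beta}$. This
respects \eqref{eq:matching}, because $\rho$ is a permutation of $I$
preserving $|\cdot|$. Let $b_{ll'}=\e_{q_0}S_1^n\eta_0$, where $n$ encodes
$((l,0),(l',0))$. Its image in $\overline\A$ is $z_{(l,0),(l',0)}^{\eta_0}$.
For a non-edge it lies in $\Bl+\Br$, so its cube vanishes in $\A$.
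\end{proof}

To make room for a diagonal action, we enlarge $\A$ to the algebra
$\Lambda=\bigoplus_{m\ge1}\Lambda_m$ with $\Lambda_m=R\otimes\A_m\otimes R$
and
\begin{equation}
\label{eq:product}
 (f\otimes b\otimes g)(f'\otimes b'\otimes g')
 =f\otimes(bf')(gb')\otimes g' .
\end{equation}
This product is associative: either bracketing of three factors gives
$f\otimes(bf')(gb'f'')(g'b'')\otimes g''$. The map
$b\mapsto1\otimes b\otimes1$ embeds $\A$ as a subalgebra. Put
\[
 V=\Lambda_1=R\otimes B\otimes R,\qquad U=R\otimes B\otimes B\otimes R .
\]
Formula \eqref{eq:product} also defines a product $V\times V\to U$, whose
values span $U$, and $\Lambda_2=U/(R\otimes K\otimes R)$.

\begin{lemma}[Quadratic relations]
\label{lem:quadratic}
Let $\Delta=\ker(V\otimes V\to\Lambda_2)$. For $m\ge2$, the kernel of the
multiplication map $V^{\otimes m}\to\Lambda_m$ is
$\Delta_m=\sum_{a+b=m-2}V^{\otimes a}\otimes\Delta\otimes V^{\otimes b}$.
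\end{lemma}

\begin{proof}
The kernel contains $\Delta_m$. Define
$\iota:R\otimes B^{\otimes m}\otimes R\to V^{\otimes m}/\Delta_m$ by
\[
 f\otimes b_1\otimes\cdots\otimes b_m\otimes g\longmapsto
 (f\otimes b_1\otimes1)\otimes(1\otimes b_2\otimes1)\otimes\cdots\otimes
 (1\otimes b_m\otimes g),
\]
where all the inner $R$-entries are $1$. Modulo $\Delta$ we have
\[
 (f\otimes b\otimes g)\otimes(f'\otimes b'\otimes g')\equiv
 (f\otimes bf'\otimes1)\otimes(1\otimes gb'\otimes g').
\]
Using this from left to right shows that $\iota$ is onto. Also $\iota$
kills $R\otimes J_m\otimes R$, since an element of $K$ in two adjacent
positions gives an element of $\Delta$ there. So $\iota$ induces a
surjection from $\Lambda_m$, and multiplication is a left inverse to it.
Both maps are therefore bijective.
\end{proof}

\section{Finite presentations from test sets}
\label{sec:presentation}

From now on the index $i$ lies in $\Z/5$. Let
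$Q=\prod_{i\in\Z/5}(T^k\times T^k)$, a free abelian group of finite rank
with elements $(s_i,t_i)_i$. For each $i$ and $m$, let $Q$ act on
$R\otimes B^{\otimes m}\otimes R$, and on its quotient $\Lambda_m$, by
\begin{equation}
\label{eq:action}
 f\otimes b\otimes g\longmapsto
 t_{i-1}^{-1}f\otimes s_i^{-1}b\,t_{i+m-1}\otimes gs_{i+m}.
\end{equation}
Write $V_i$, $U_i$ and $\Lambda_{i,m}$ for $V$, $U$ and $\Lambda_m$ with
this action. The products
\begin{equation}
\label{eq:equivariant}
 V_i\times V_{i+1}\to U_i,\qquad
 \Lambda_{i,m}\times\Lambda_{i+m,m'}\to\Lambda_{i,m+m'}
\end{equation}
are equivariant, because $t_{i+m-1}$ cancels in $bf'$ and $s_{i+m}$
cancels in $gb'$.

Let $G_\Gamma$ be generated by the group $Q$ and by symbols $x_i(v)$ and
$y_i(u)$, for $v\in V$ and $u\in U$, subject to
\begin{gather}
 x_i:V_i\to G_\Gamma\text{ and }y_i:U_i\to G_\Gamma
   \text{ are $Q$-equivariant homomorphisms},\label{eq:G1}\\[3pt]
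 [x_i,x_{i+2}]=[y_i,x_i]=[y_i,x_{i+1}]=[y_i,y_{i+1}]=1,
   \label{eq:G2}\\[3pt]
 [x_i(v),x_{i+1}(v')]=y_i(vv'),\label{eq:G3}\\[3pt]
 y_i(R\otimes K\otimes R)=1.\label{eq:G4}
\end{gather}
Here $Q$ acts on $G_\Gamma$ by conjugation, and \eqref{eq:G2} is imposed
for all arguments.

Let $L,L'$ be modules over $\F$ for an abelian group. Call
$\Omega\subseteq L\times L'$ \emph{closed} if it is invariant under the
diagonal action and all the sections $\{v:(v,v')\in\Omega\}$ and
$\{v':(v,v')\in\Omega\}$ are subspaces. A \emph{test set} for $(L,L')$ is
a finite subset of $L\times L'$ contained in no proper closed subset.

\begin{lemma}[Test sets]
\label{lem:test}
One can compute test sets for the pairs of $Q$-modules
\begin{gather*}
 (V_i,V_i),\quad(V_i,V_{i+1}),\quad(V_i,V_{i+2}),\\
 (U_i,U_i),\quad(U_i,V_i),\quad(U_i,V_{i+1}),\quad(U_i,U_{i+1}).
\end{gather*}
Moreover, $V_i$ and $U_i$ are explicit finite direct sums of modules
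$O^{\otimes r}$ on which $Q$ acts through an epimorphism $Q\to T^r$. For
each listed pair $(L,L')$, one can compute a test set for each summand of
$L$ paired with each summand of $L'$.
\end{lemma}

\begin{proof}
We use four rules. Note that a test set for a subgroup of the acting
group is a test set for the whole group.

\emph{Sums.} For two finite direct sums, the union of test sets for all
pairs of summands is a test set.

\emph{Tensor products.} Let $X_h$ be a test set for $(L_h,L_h')$ over
$Q_h$, where $h=1,2$. Then the pairs $(v_1\otimes v_2,v_1'\otimes v_2')$
with $(v_h,v_h')\in X_h$ form a test set over $Q_1\times Q_2$. Indeed, let
$\Omega$ be closed and contain them. Fixing $(v_2,v_2')\in X_2$ and using
$X_1$ allows $(v_1,v_1')$ to be arbitrary. Fixing that pair and using
$X_2$ allows $(v_2,v_2')$ to be arbitrary. Pure tensors span.

\emph{Trivial action.} Suppose that a subgroup acts trivially on $L$ and
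that a finite set $X'$ generates $L'$ over this subgroup. If a finite set
$X$ generates $L$ over the whole group, then $X\times X'$ is a test set:
a closed set containing it contains $X\times L'$, and then $L\times L'$.

\emph{Equal actions.} The set $\{(1,1),(1,\xi),(\xi,1)\}$ is a test set
for $(O,O)$ over $T$. Suppose that a closed set $\Omega$ contains
$(\xi^a,\xi^b)$ for $|a-b|\le m$, where $m\ge1$. It contains
$(1+\xi,\xi^m+\xi^{m+1})$ and $(\xi,\xi^m+\xi^{m+1})$, hence
$(1,\xi^{m+1})$. By symmetry and induction it contains all pairs of
Laurent polynomials, and a power of $1+\xi$ moves any pair to such a pair.

Let $O_{a,b}$ denote $O$ with $(s,t)\in T\times T$ acting as $s^at^b$.
Regard $Q$ as a product of copies of $T\times T$, indexed by a site in
$\Z/5$ and a counter. By \eqref{eq:bimodule} and \eqref{eq:action}, each
module in the statement is a finite direct sum of tensor products, with
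one factor for each copy of $T\times T$. The factors are as follows, where
$\epsilon\in\{1,5\}$ depends on the summand and the counter.
\[
\begin{array}{c|ccccc}
 \text{site}&i-1&i&i+1&i+2&i+3\\ \hline
 V_i&O_{0,-1}&O_{-\epsilon,1}&O_{1,0}&\F&\F\\
 V_{i+1}&\F&O_{0,-1}&O_{-\epsilon,1}&O_{1,0}&\F\\
 V_{i+2}&\F&\F&O_{0,-1}&O_{-\epsilon,1}&O_{1,0}\\
 U_i&O_{0,-1}&O_{-\epsilon,0}&O_{0,1}&O_{1,0}&\F\\
 U_{i+1}&\F&O_{0,-1}&O_{-\epsilon,0}&O_{0,1}&O_{1,0}
\end{array}
\]
The decomposition $O=\bigoplus_{a=0}^4\xi^a\varphi(O)$ splits $O_{-5,0}$
into five copies of $O_{-1,0}$. After this splitting, the summands have
the asserted form.

By the first two rules, it remains to treat the two factors that a listed
pair has in one column. If one is $\F$, use the third rule. Otherwise call
them $O_{a,b}$ and $O_{a',b'}$. If $b=b'\ne0$, use the fourth rule for
$1\times T$. If exactly one of $b,b'$ is $0$, use the third rule for
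$1\times T$. If $b=b'=0$, the table gives $a=a'=\pm1$; use the fourth rule
for $T\times1$. If $b=-b'\ne0$, the table shows that the factors are
$O_{0,-1}$ and $O_{-\epsilon,1}$. The latter is finitely generated over
$T\times1$, so the third rule applies.
\end{proof}

\begin{proposition}[Finite presentation]
\label{prop:fp}
A finite presentation of $G_\Gamma$, and words representing the elements
$x_i(v)$, can be computed from $\Gamma$.
\end{proposition}

\begin{proof}
For each summand $L=O^{\otimes r}$ of a module $V_i$ or $U_i$, we have
\[
 L\rtimes Q\cong(O^{\otimes r}\rtimes T^r)\times\ker(Q\to T^r).
\]
Lemma~\ref{lem:baumslag} gives a finite presentation of this group.
Amalgamate these finitely many groups along $Q$.

For two equivariant homomorphisms from modules into a group, the pairs of
arguments with commuting images form a closed set. So commutation on a
test set implies commutation everywhere. By Lemma~\ref{lem:test}, finitely
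many relations make the summands of each $V_i$ commute, and likewise those
of each $U_i$. This gives \eqref{eq:G1}. Finitely many more give
\eqref{eq:G2}.

Now $y_i(U)$ commutes with $x_i(V)$ and $x_{i+1}(V)$. The commutator
identities and \eqref{eq:equivariant} show that the pairs $(v,v')$
satisfying \eqref{eq:G3} form a closed set. It suffices to impose
\eqref{eq:G3} on a test set for $(V_i,V_{i+1})$.

Finally, $t_{i-1},s_i,t_{i+1},s_{i+2}$ vary independently in $T^k$, which
spans $R$. So $R\otimes K\otimes R\le U_i$ is generated over $Q$ by the
elements $1\otimes\kappa\otimes1$, with $\kappa$ in a finite generating set
of the bimodule $K$. Finitely many relations therefore give \eqref{eq:G4}.
Every relation imposed holds in $G_\Gamma$, and every choice was explicit.
\end{proof}

\section{Root elements and nilpotency}
\label{sec:roots}

Let $N\le G_\Gamma$ be generated by the groups $x_i(V)$. It contains each
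$y_i(U)$ and is normal, and $G_\Gamma=NQ$. Hence $G_\Gamma'\le N$.

A \emph{path} is a sequence $u=(i;v_1,\ldots,v_m)$ with $m\ge1$ and
$v_1,\ldots,v_m\in V$. Its length is $|u|=m$, and its \emph{type} is
$(i,i+m)\in(\Z/5)^2$. It is \emph{open} if $5\nmid m$. Paths $u,u'$ of
types $(i,j)$ and $(j,l)$ have a concatenation $uu'$. If all three paths
are open, this factorization is a \emph{cut} of $uu'$ at the vertex $j$.
An open path of length $2$ has one cut, and one of length $3$ has two. A
longer open path has a cut at each of the three vertices outside its type.

\begin{lemma}[Steinberg relations]
\label{lem:steinberg}
There are elements $x(u)\in N$, indexed by the open paths, with
$x(i;v)=x_i(v)$ and with the following properties. If $u,u'$ have types
$(i,j)$ and $(h,l)$, then
\begin{alignat}{2}
 [x(u),x(u')]&=x(uu')&\qquad&(j=h,\ i\ne l),\label{eq:St1}\\
 [x(u),x(u')]&=1&\qquad&(j\ne h,\ i\ne l).\label{eq:St2}
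\end{alignat}
Moreover, $x(i;v_1,\ldots,v_m)=1$ whenever $v_1\cdots v_m=0$ in $\Lambda$.
\end{lemma}

\begin{proof}
Put $x(i;v,v')=y_i(vv')$. Suppose that $m\ge2$, that $x(u)$ is defined for
$|u|\le m$, and that \eqref{eq:St1} holds for $|uu'|\le m$.

We first prove \eqref{eq:St2} for $|u|,|u'|\le m$, by induction on
$|u|+|u'|$. By symmetry, assume $|u|\ge|u'|$. If $u$ has a cut
$u_1u_2$ at a vertex outside $\{h,l\}$, then $x(u')$ commutes with $x(u_1)$
and $x(u_2)$, hence with $x(u)$. Such a cut exists when $|u|\ge4$. Three
cases remain.
\begin{itemize}
\item $|u|=1$. Then $h\in\{i,i\pm2\}$, and \eqref{eq:G1} or \eqref{eq:G2}
applies.
\item $|u|=2$ and $i+1\in\{h,l\}$. Then $x(u')$ is a value of $x_i$,
$x_{i+1}$, $y_{i-1}$ or $y_{i+1}$, and \eqref{eq:G2} applies.
\item $|u|=3$ and $\{h,l\}=\{i+1,i+2\}$. Since $|u'|\le3$, the element
$g=x(u')$ lies in $x_{i+1}(V)$. Write $x(u)=[a,b]$ with $a\in y_i(U)$ and
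$b\in x_{i+2}(V)$. Then $a^g=a$ and $b^g=cb$ with $c\in y_{i+1}(U)$. As
$[a,c]=1$, we get $x(u)^g=[a,cb]=x(u)$.
\end{itemize}

Now let $u$ be open of length $m+1$. We define $x(u)$ by \eqref{eq:St1}
and must show that all cuts give the same value. Two cuts at different
vertices yield $u=u_1u_2u_3$, where the four endpoints are distinct
vertices. Put
\[
 a=x(u_1),\quad b=x(u_2),\quad c=x(u_3),\quad
 p=[a,b]=x(u_1u_2),\quad q=[b,c]=x(u_2u_3).
\]
The cases of \eqref{eq:St2} just proved give $[a,c]=[p,a]=[q,b]=[p,q]=1$.
Hence
\[
 p^c=[a,qb]=p\,[a,q]^b=p\,[pa,q]=p\,[a,q],
\]
so $[p,c]=[a,q]$, as required. Between two cuts at the same vertex there
is a cut at another vertex, and we compare both with it. This completes
the construction.

By \eqref{eq:St2}, elements of one type commute, and elements of type
$(i,l)$ commute with those of types $(i,j)$ and $(j,l)$. So the commutator
in \eqref{eq:St1} is multiplicative in each argument. By induction on $m$,
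the map $(v_1,\ldots,v_m)\mapsto x(i;v_1,\ldots,v_m)$ is multiadditive. It
thus extends to a homomorphism $V^{\otimes m}\to N$, and \eqref{eq:St1}
extends to tensors.

For $m=2$ this homomorphism kills $\Delta$, by \eqref{eq:G4}. For $m\ge3$,
consider a term $V^{\otimes a}\otimes\Delta\otimes V^{\otimes b}$ of
$\Delta_m$. There are at least two cuts, so some cut does not separate the
two positions of $\Delta$. Induction and \eqref{eq:St1} show that this
term is killed. Lemma~\ref{lem:quadratic} gives the last assertion.
\end{proof}

\begin{proposition}[Nilpotency]
\label{prop:nilpotent}
If $\A_m=0$ for some $m$, then $N$ is nilpotent.
\end{proposition}

\begin{proof}
Let $N_d$ be the normal closure in $N$ of the elements $x(u)$ with
$|u|\ge d$. Then $N_1=N$, and $N_m=1$ by Lemma~\ref{lem:steinberg}. It
suffices to prove $N_d/N_{d+1}\le Z_2(N/N_{d+1})$. Work in $N/N_{d+1}$.

We claim that $[x(u),x(u')]$ is central if $u,u'$ have types $(i,j)$ and
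$(j,i)$, with $j\ne i\pm1$ and $|u|+|u'|\ge d$. Let $g=x(w)$, $|w|=1$. If
the type of $w$ avoids $i$ and $j$, then $g$ commutes with both entries.
Otherwise, after interchanging $u$ and $u'$ if necessary, $w$ has type
$(j,h)$ or $(h,i)$ with $h\notin\{i,j\}$. Then $g$ commutes with $x(u')$,
and $x(u)^g=c\,x(u)$, where $c=x(uw)$ or $c=x(wu)^{-1}$ respectively. The
path $u'uw$, respectively $wuu'$, is open and longer than $d$. So $c$
commutes with $x(u')$, and
\[
 [x(u),x(u')]^g=[c\,x(u),x(u')]=[x(u),x(u')].
\]
This proves the claim.

Now let $u$ be open of length $d$ and type $(i,j)$, and let $g=x(w)$ with
$|w|=1$. By \eqref{eq:St1} and \eqref{eq:St2}, $[x(u),g]=1$ unless $w$ has
type $(j,i)$. In that case $j=i+4$. Cut $u=u_1u_2$ at the vertex $i+2$,
which is adjacent to neither $i$ nor $j$, and put
\[
 a=x(u_1),\qquad b=x(u_2),\qquad a'=x(wu_1)^{-1},\qquad b'=x(u_2w).
\]
Then $a^g=aa'$ and $b^g=bb'$. We have $[a,a']=[b,b']=1$ by \eqref{eq:St2},
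and $[a',b']=1$ because $x(wuw)=1$. By the claim, $[a,b']$ and $[a',b]$
are central. Modulo the centre, therefore,
\[
 x(u)^g=[aa',bb']\equiv[a,b][a',b']=x(u).
\]
The elements $g$ generate $N$, so $x(u)$ lies in the second centre.
\end{proof}

Residual finiteness in the next statement is a special case of a result of
Bieri and Strebel \cite{BS}. Test sets give a short direct proof.

\begin{proposition}[Class two]
\label{prop:classtwo}
If $\A_3=0$, then $\gamma_3N=1$ and $G_\Gamma$ is residually finite.
\end{proposition}

\begin{proof}
Let $Y$ be generated by the groups $y_i(U)$. Paths of lengths $1$ and $2$
never have opposite types, and $x(u)=1$ for $|u|=3$. So $Y$ is central in
$N$ by Lemma~\ref{lem:steinberg}. As $N/Y$ is abelian, $\gamma_3N=1$.

Let $1\ne g\in G_\Gamma$. The $Q$-module $Y$ is finitely generated. By (C3)
for $Y\rtimes Q$, it has a submodule $Y_0$ of finite index with
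$g\notin Y_0$. This is a normal subgroup of $G_\Gamma$, and it suffices to
show that $G_\Gamma/Y_0$ is residually finite.

Let $Q_0\le Q$ have finite index and act trivially on $Y/Y_0$. The
commutator map $V_i\otimes V_{i+1}\to Y/Y_0$ factors through the
coinvariants $(V_i\otimes V_{i+1})_{Q_0}$ of the diagonal action. A test
set gives finitely many generators of $V_i\otimes V_{i+1}$ over $Q$, so
these coinvariants are finite. The group $Q\times Q$ acts on them. Choose
$Q_1\le Q$ of finite index such that $Q_1\times Q_1$ acts trivially for
every $i$. Then $x_i(vh-v)$ is central in $N/Y_0$ for all $v\in V_i$ and
$h\in Q_1$. The elements $vh-v$ span a subspace of finite index in $V_i$.
Hence $Z(N/Y_0)$ has finite index in $N/Y_0$. Its product with the image
of $Q$ is a metabelian subgroup of finite index in $G_\Gamma/Y_0$, and
(C3) applies.
\end{proof}

\begin{proposition}[Loops and long walks]
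\label{prop:large}
\leavevmode
\begin{enumerate}
\item[\rm(a)] If $\Gamma$ has a loop, then $F_2\le G_\Gamma$.
\item[\rm(b)] If $\{l:(l,l)\in\Gamma\}$ is not recursive, then $G_\Gamma$
has unsolvable word problem.
\item[\rm(c)] If $\Gamma$ has arbitrarily long walks without repeated
vertices, then $G_\Gamma$ satisfies no nontrivial law.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:equivariant}, $Q$ acts by automorphisms on the ring
$\F1\oplus\bigoplus_{i,m}\Lambda_{i,m}E_{i,i+m}$ of $5\times5$ matrices. In
the semidirect product of its unit group with $Q$, the assignments
\[
 x_i(v)\longmapsto1+vE_{i,i+1},\qquad y_i(u)\longmapsto1+uE_{i,i+2}
\]
satisfy \eqref{eq:G1}--\eqref{eq:G4}. Let $N_0\le G_\Gamma$ be generated by
the elements $g_{i,l,l'}=x_i(1\otimes b_{ll'}\otimes1)$. Its image has
entries in $\F\oplus\A$. Applying $\theta$ to the entries gives a
representation of $N_0$ over $\F[\zeta]$ with
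\begin{equation}
\label{eq:representation}
 g_{i,l,l'}\longmapsto1+\zeta\,E_{(l,0),(l',0)}\otimes E_{i,i+1}
 \qquad\bigl((l,l')\in\Gamma\bigr).
\end{equation}

(a) For a loop at $l$, the group generated by the $g_{i,l,l}$ maps onto
$\gp{1+\zeta E_{i,i+1}:i\in\Z/5}$. Taking commutators, we see that the
image contains $1+X$ and $1+X'$, where $X=\zeta E_{01}$ and
$X'=\zeta^4E_{10}$. Consider a nonempty alternating product of factors
$1+aX$ and $1+a'X'$ with nonzero coefficients. Its term of highest degree
in $\zeta$ is a nonzero multiple of an alternating word in $X,X'$, and
such a word is nonzero. So $\gp{1+X,1+X'}\cong\Z/5*\Z/5$. This contains
$F_2$, which lifts to $G_\Gamma$.

(b) The element $[[g_{0,l,l},g_{1,l,l}],g_{2,l,l}]$ is nontrivial if
$(l,l)\in\Gamma$, by \eqref{eq:representation}. Otherwise $b_{ll}^3=0$, and
it is trivial by Lemma~\ref{lem:steinberg}.

(c) Let $l_0,\ldots,l_m$ be a walk with distinct vertices, and specialize
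$\zeta$ to $1$. The images of the $g_{h,l_h,l_{h+1}}$, $0\le h<m$, generate
the unitriangular group $\mathrm{UT}_{m+1}(\F)$. Every finite $5$-group
embeds in such a group. A law of $G_\Gamma$ therefore holds in all finite
$5$-groups, and so is trivial.
\end{proof}

\section{Certificates and reductions}
\label{sec:reductions}

\begin{proposition}[Enumeration]
\label{prop:enumeration}
For $a\ge2$ and $n\ge0$, the set $\Met_{a,n}$ is recursively enumerable.
\end{proposition}

\begin{proof}
Let $G=G(P)$. A certificate consists of finite sets of words $X,Y$ and an
integer $m\ge1$ such that, with $H=G/\nc X$:
\begin{enumerate}
\item[(1)] the left-normed commutator $[x,g_1,\ldots,g_n]$ is trivial in
$G$ for all $x\in X$ and all generators $g_1,\ldots,g_n$;
\item[(2)] $\gp Y$ is normal in $H$, and $H/\nc Y$ is metabelian;
\item[(3)] $H/\gamma_mH$ satisfies the law $[\gamma_a,\gamma_2]=1$;
\item[(4)] $\gp Y\to H/\gamma_mH$ is injective.
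\end{enumerate}
Each condition is recursively enumerable. Conditions (1) and (3) ask for
finitely many explicit words to be trivial in a finitely presented group.
For (2), search for expressions of the conjugates of $Y$ by generators and
their inverses as words in $Y$, and use \cite[Theorem~1.1]{Jay}. For (4),
compute a presentation of the image on $Y$ by (C5), and verify its
relators in $H$.

Given a certificate, $H$ embeds in $H/\gp Y\times H/\gamma_mH$, so
$[\gamma_aH,H']=1$. By (1), $\nc X\le Z_n(G)$. Hence $P\in\Met_{a,n}$.

Conversely, let $P\in\Met_{a,n}$, and put $H=G/[\gamma_aG,G']$ and
$A=\gamma_aH$. Then $A$ is central in $H'$, and $H'/A$ is finitely
generated and nilpotent. So $H'=LA$ for a finitely generated nilpotent
group $L$, and $H''=L'$ is finitely generated and nilpotent. The group $G$
is solvable, so $H/H''=G/G''$ is finitely presented by (C4). Thus $H$ is
finitely presented, and $[\gamma_aG,G']=\nc X$ for a finite set $X$. Take
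for $Y$ a finite generating set of $H''$. Then (1)--(3) hold for every $m$.

The group $A$ is a finitely generated module over the commutative
noetherian ring $\Z[H/H']$. If $\mathfrak a$ is the augmentation ideal,
then $\gamma_{a+j}H=A\mathfrak a^j$. The three subgroup lemma gives
\[
 [H'',\underbrace{H,\ldots,H}_{2a}]\le
 \prod_{\substack{i+j=2a+4\\ i,j\ge2}}[\gamma_iH,\gamma_jH]=1 .
\]
So $(A\cap H'')\mathfrak a^{2a}=0$. By the Artin--Rees lemma,
$H''\cap\gamma_mH=1$ for large $m$, which is (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Fix a recursively enumerable, nonrecursive set $W\subseteq\N$ and a
computable bijection $\pi$ from $\N^2$ to the positive integers. Let
$G_e=G_\Gamma$, where $\Gamma$ consists of the loops at those $\pi(n,m)$
with $n\notin W_e$ and $m\notin W$. Its complement is enumerable uniformly
in $e$, so Proposition~\ref{prop:fp} supplies the presentation. If
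$W_e=\N$, then $\Gamma$ is empty. Proposition~\ref{prop:algebra} gives
$\A_3=0$, and Proposition~\ref{prop:classtwo} applies. If $W_e\ne\N$, the
set of loops is nonempty and nonrecursive, and
Proposition~\ref{prop:large}(a),(b) applies.

Let $H_e=G_\Gamma$, where now
\[
 \Gamma=\{(l,l'):1\le l<l',\ l\notin W_e,\ l'\notin W_e\}.
\]
If $W_e$ is cofinite, the walks have bounded length. Then $H_e'$ is
nilpotent by Propositions~\ref{prop:algebra} and~\ref{prop:nilpotent}.
Otherwise there is an infinite increasing walk, and
Proposition~\ref{prop:large}(c) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:properties}]
Each property in the first list holds for $G_e$ exactly when $W_e=\N$.
Each property in the second holds for $H_e$ exactly when $W_e$ is
cofinite. So (C1) gives hardness.

For the upper bounds, triviality of a word in $G(P)$ is a $\Sigma^0_1$
condition. Hence satisfying a given law is $\Pi^0_2$, uniformly in the
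law. Having no subgroup $F_2$ means that every pair of words satisfies
some nontrivial relation. Residual finiteness means that every word is
trivial or survives in some finite quotient. By (C6), amenability of a
group on $n\ge1$ generators means that for every $r\ge1$ there is $m\ge1$
with $c_m\ge(2n-1/r)^m$. All three conditions are $\Pi^0_2$. A property in
the second list asks for the existence of a nilpotency class, of a
homomorphism to a finite group together with a derived length for its
kernel, or of a nontrivial law. Once this is chosen, a $\Pi^0_2$ condition
remains. These properties are therefore $\Sigma^0_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(i) is Proposition~\ref{prop:enumeration}. For $d\ge3$ we have
$F_n^{(d)}\le\gamma_3(F_n')$. So each set in (ii) is defined by one
nontrivial law in some $\gamma_3(F_n')$, and
Corollary~\ref{cor:properties} applies. The set $\Sol$ is $\Sigma^0_3$,
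being the union of the uniformly $\Pi^0_2$ sets $\Sol_d$. By
Theorem~\ref{thm:separation}, $H_e$ is solvable exactly when $W_e$ is
cofinite, which proves (iii).

Finally, membership in $\Sol_0$ or $\Sol_1$ is witnessed by triviality of
the generators or of their commutators, and $\Sol_2$ is enumerable by
\cite{Jay}. A $\Pi^0_2$-complete set is not recursively enumerable.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Abels} H.~Abels, An example of a finitely presented solvable
group, in \emph{Homological Group Theory}, London Math. Soc. Lecture Note
Ser. 36, 1979, 205--211.

\bibitem{Baumslag} G.~Baumslag, Subgroups of finitely presented metabelian
groups, \emph{J. Austral. Math. Soc.} 16 (1973), 98--110.

\bibitem{BCRS} G.~Baumslag, F.~B. Cannonito, D.~J.~S. Robinson and
D.~Segal, The algorithmic theory of polycyclic-by-finite groups,
\emph{J. Algebra} 142 (1991), 118--149.

\bibitem{BS} R.~Bieri and R.~Strebel, Valuations and finitely presented
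metabelian groups, \emph{Proc. London Math. Soc.} (3) 41 (1980), 439--464.

\bibitem{BCR} I.~Bilanovic, J.~Chubb and S.~Roven, Detecting properties
from descriptions of groups, arXiv:1903.05143.

\bibitem{BR} W.~W. Boone and H.~Rogers, Jr., On a problem of J.~H.~C.
Whitehead and a problem of Alonzo Church, \emph{Math. Scand.} 19 (1966),
185--192.

\bibitem{Chiodo} M.~Chiodo, On torsion in finitely presented groups,
arXiv:1107.1489.

\bibitem{Davis} M.~Davis, A note on universal Turing machines, in
\emph{Automata Studies}, Princeton University Press, 1956, 167--175.

\bibitem{EGMM} C.~J. Eagle, I.~Goldbring, T.~H. McNicholl and R.~Miller,
Effectively nuclear $C^*$-algebras, arXiv:2611.17446.

\bibitem{Hall} P.~Hall, On the finiteness of certain soluble groups,
\emph{Proc. London Math. Soc.} (3) 9 (1959), 595--622.

\bibitem{Jay} A.~Jayadevan, Finite presentations of metabelian groups:
effective enumeration via Laurent relations, arXiv:2609.10281.

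\bibitem{Kesten} H.~Kesten, Full Banach mean values on countable groups,
\emph{Math. Scand.} 7 (1959), 146--156.

\bibitem{Kh81} O.~G. Kharlampovich, A finitely presented solvable group
with unsolvable word problem, \emph{Math. USSR-Izv.} 19 (1982), 151--169.

\bibitem{Kh89} O.~G. Kharlampovich, The word problem for solvable Lie
algebras and groups, \emph{Math. USSR-Sb.} 67 (1990), 489--525.

\bibitem{KMS} O.~Kharlampovich, A.~Myasnikov and M.~Sapir, Algorithmically
complex residually finite groups, arXiv:1204.6506.

\bibitem{KM} S.~Krsti\'c and J.~McCool, Presenting
$\mathrm{GL}_n(k\langle T\rangle)$, \emph{J. Pure Appl. Algebra} 141
(1999), 175--183.

\bibitem{Lempp} S.~Lempp, The computational complexity of torsion-freeness
of finitely presented groups, \emph{Bull. Austral. Math. Soc.} 56 (1997),
273--277.

\bibitem{MR} A.~R. Meyer and D.~M. Ritchie, The complexity of loop
programs, in \emph{Proc. 22nd ACM National Conference}, 1967, 465--469.

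\bibitem{Miller} C.~F. Miller III, Decision problems for groups: survey
and reflections, in \emph{Algorithms and Classification in Combinatorial
Group Theory}, MSRI Publ. 23, Springer, 1992, 1--59.

\bibitem{Rauzy} E.~Rauzy, Remarks and problems about algorithmic
descriptions of groups, arXiv:2111.01190.

\bibitem{Rem} V.~N. Remeslennikov, On finitely presented groups, in
\emph{Proc. Fourth All-Union Symposium on the Theory of Groups},
Novosibirsk, 1973, 164--169.

\bibitem{Soare} R.~I. Soare, \emph{Recursively Enumerable Sets and
Degrees}, Springer, 1987.
\end{thebibliography}
\end{document}
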